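\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem*{theorem}{Theorem}
\newtheorem*{lemma}{Lemma}
\newtheorem{step}{Step}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\PML}{\mathcal{PML}}

\begin{document}
\title{Isometries of the length spectrum metrics on Teichm\"uller space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the analogue of Royden's theorem for the length spectrum metric on
the Teichm\"uller space of a surface of finite type, and more generally for the
symmetrizations
\[
d_p(x,y)=\|(L(x,y),L(y,x))\|_p \qquad (1\le p\le\infty)
\]
of Thurston's metric $L$. Apart from the usual identification of the spaces of
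the once-punctured torus and the four-punctured sphere, every surjective
isometry between two Teichm\"uller spaces is induced by a homeomorphism of the
surfaces. For $p<\infty$ the same holds for isometries between connected open
subsets.
\end{abstract}
\maketitle

A basic question about a metric on Teichm\"uller space is whether it has
isometries other than the mapping classes. Outside a few cases of low
complexity, the answer is negative for the Teichm\"uller metric, by Royden's
theorem \cite{Ro}, and for the Weil--Petersson metric \cite{MW}. This paper
treats the metrics obtained by comparing the lengths of closed geodesics.

Let $S=S_{g,n}$ be an orientable surface of genus $g$ with $n$ punctures, where
$3g-3+n\ge1$, and let $\T(S)$ be the space of marked complete hyperbolic
structures of finite area on $S$. A \emph{curve} is an isotopy class of
essential non-peripheral simple closed curves, and $\ell_\alpha(x)$ is the
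length of the curve $\alpha$ at $x\in\T(S)$. Thurston's asymmetric metric
\cite{Th} and its symmetrizations are
\begin{gather*}
L(x,y)=\sup_\alpha\log\frac{\ell_\alpha(y)}{\ell_\alpha(x)},\qquad
d_\infty(x,y)=\max\{L(x,y),L(y,x)\},\\
d_p(x,y)=\bigl(L(x,y)^p+L(y,x)^p\bigr)^{1/p}\qquad(1\le p<\infty).
\end{gather*}
The oldest of these is the \emph{length spectrum metric} $d_\infty$, which goes
back to Sorvali \cite{So}. See \cite{PT} and \cite{CR} for its comparison with
the Teichm\"uller metric.

The isometries of $L$ are known. Walsh \cite{Wa1} determined them for all but a
few surfaces. Local and infinitesimal rigidity were then proved by Dumas,
Lenzhen, Rafi and Tao \cite{DLRT} for the once-punctured torus, and in higher
complexity by Pan \cite{Pa} and by Huang, Ohshika and Papadopoulos \cite{HOP}.
These results do not apply to the symmetric metrics, because symmetrization can
create new isometries. It does so for the Hilbert and Thompson metrics of
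symmetric cones \cite{Wa2}, though not for Outer space \cite{FM}. To our
knowledge the problem for Teichm\"uller space has remained open for every $p$.

Our starting point is that $d_1(x,y)$ is the diameter of the range of the
function $\alpha\mapsto\log\ell_\alpha(y)-\log\ell_\alpha(x)$. Gy\H ory and
Moln\'ar \cite{GM} determined the linear bijections of $C(X)$ which preserve
the diameter of the range (see also \cite{LRW} for the related Hilbert
geometry). Their idea is that the diameter is additive exactly on families of
functions with a common pair of extremal points. An isometry therefore acts on
\emph{pairs}, and one then shows that this action comes from an action on
points. We apply this plan to the differential of an isometry. They pass from
pairs to points by means of Urysohn functions, which a finite dimensional
tangent space does not contain. We use Ax's transcendence theorem instead.

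\begin{theorem}
Let $S,S'$ be surfaces as above, both different from $S_{0,4}$, and let
$1\le p\le\infty$. Let $U\subset\T(S)$ and $U'\subset\T(S')$ be nonempty
connected open sets. If $p=\infty$, assume that $U=\T(S)$ and $U'=\T(S')$. A
bijection $f:U\to U'$ preserves $d_p$ if and only if it is the restriction of
the map $\T(S)\to\T(S')$ induced by a homeomorphism $S\to S'$.
\end{theorem}

\begin{remark}
The homeomorphism may reverse orientation. Nothing is lost by omitting
$S_{0,4}$. This surface and $S_{1,1}$ both cover the orbifold
$(2,2,2,\infty)$. The resulting bijection $\T(S_{1,1})\to\T(S_{0,4})$ doubles
the lengths of all curves, so it preserves every $d_p$.

For $p<\infty$ the proof uses only the conclusion of Step~\ref{Sa} below, so it
applies equally to the path metric induced by $d_p$. Also, an isometry of $L$
is an isometry of $d_1$. Hence the theorem contains the global and local
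rigidity of Thurston's metric, which we do not use.
\end{remark}

\begin{proof}[Proof of Theorem]
A homeomorphism induces a bijection of curves, so the sufficiency is clear.
Suppose that $f$ preserves $d_p$.

Write $\T=\T(S)$, let $\cC$ be the set of curves, and let $\ML$ and $\PML$ be
the spaces of compactly supported measured laminations and of their projective
classes. Primes refer to $S'$, and analytic means real analytic. We need the
following known facts.

\smallskip
(a) The space $\PML$ is a sphere of positive dimension in which $\cC$ is dense.
The lengths of finitely many suitable curves give a proper analytic embedding
of $\T$ in a Euclidean space: take a pants decomposition, dual curves and their
Dehn twists \cite{FLP}. For $0\ne\mu\in\ML$ the function $\ell_\mu$ is positive
and analytic, and it is continuous in $(\mu,x)$ together with all its
derivatives in $x$ \cite{Ke2}. In particular, $d_p$ induces the usual topology.

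\smallskip
Put $u_\mu=\log\ell_\mu$ and $k_\mu=du_\mu$. The form $k_\mu$ depends only on
the projective class of $\mu$. For $x\in\T$ and $v\in T_x\T$ let
\[
\|v\|=\max_{\mu\in\PML}k_\mu(v),\qquad
N_\mu(x)=\{v\in T_x\T: k_\mu(v)=\|v\|\}.
\]

(b) For each $x$, the map $\mu\mapsto k_\mu(x)$ is injective on $\PML$, and
$\|v\|>0$ for $v\neq0$ \cite[Theorem 5.1]{Th}. The cone $N_\alpha(x)$ has
nonempty interior for every $\alpha\in\cC$, and almost every $v\in T_x\T$ lies
in one of these cones \cite[Section 10]{Th}; see also \cite{DLRT,Pa,HOP}. Since
the cones are convex, the union of their interiors is dense. By injectivity,
$N_\mu(x)$ has interior points only if $\mu$ is a multiple of a curve.

\smallskip
(c) A curve of length $\ell$ has an embedded collar $[-w,w]\times\R/\Z$ with
metric $dr^2+\ell^2\cosh^2r\,d\theta^2$, where $\sinh w\sinh(\ell/2)=1$
\cite{Bu}. For distinct curves $\alpha,\beta$ with intersection number
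$i(\alpha,\beta)$ we have
\begin{equation}\label{E:collar}
\inf\{\ell_\beta(x):\ell_\alpha(x)=\varepsilon\}
=2i(\alpha,\beta)\log(1/\varepsilon)+O(1)\qquad(\varepsilon\to0).
\end{equation}
The collar gives the lower bound. The upper bound is obtained by pinching
$\alpha$ with the other Fenchel--Nielsen coordinates fixed.

\smallskip
For distinct curves $\alpha,\beta$, the forms $k_\alpha,k_\beta$ are linearly
independent somewhere. Indeed, the lengths of disjoint curves belong to a
system of Fenchel--Nielsen coordinates, and if the curves cross, twisting along
$\alpha$ changes $\ell_\beta$ but not $\ell_\alpha$. By analyticity, the set
\[
X=\{x\in U: k_\alpha(x),k_\beta(x)\text{ are independent whenever }
\alpha\ne\beta\}
\]
is residual in $U$.

Call a homeomorphism $\Phi:\T\to\T'$ \emph{spectral} if
\[
\{\ell_{\mu'}\circ\Phi:\mu'\in\ML'\}=\{\ell_\mu:\mu\in\ML\}.
\]
By (a), such a map is an analytic diffeomorphism. We shall show that $f$ is the
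restriction of a spectral map and that spectral maps come from homeomorphisms.

The transcendence tool is the following lemma. The maximality argument in its
proof is standard in the theory of exponential fields; compare \cite{Ki}.

\begin{lemma}
Let $\F$ be the fraction field of the ring of analytic functions on a connected
open subset of a Euclidean space, and let $\R\subset E_0\subset\F$ be a field
of finite transcendence degree over $\R$. Let $W\supset\R$ be a $\Q$-linear
space of analytic functions with $e^w\in E_0$ for all $w\in W$. Then there is a
$\Q$-subspace $Y$ with $\R\subset Y\subset W$ and $\dim_\Q Y/\R<\infty$, such
that elements of $W$ which are $\Q$-linearly independent modulo $Y$ are
algebraically independent over $E_0(Y)$.
\end{lemma}

By Ax's theorem \cite[Theorem 3]{Ax}, if $w_1,\dots,w_m$ are $\Q$-linearly
independent modulo constants, then $\R(w_1,\dots,w_m,e^{w_1},\dots,e^{w_m})$
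has transcendence degree at least $m$ over $\R$. Hence the integers
\[
\delta(Y)=\dim_\Q Y/\R-\operatorname{trdeg}_{E_0}E_0(Y)
\]
are bounded above by $\operatorname{trdeg}_\R E_0$. Choose $Y$ with $\delta(Y)$
maximal. Adjoining finitely many elements which are linearly independent modulo
$Y$ but algebraically dependent over $E_0(Y)$ would increase $\delta$. This
proves the lemma.

\begin{step}\label{Sa}
The map $f$ is a $C^1$ diffeomorphism, and $df$ preserves the norm
$|v|=\|(\|v\|,\|{-v}\|)\|_p$.
\end{step}

By (a) and the compactness of $\PML$, the first and second derivatives of
$u_\mu$ are locally bounded, uniformly in $\mu$. Thus $|\cdot|$ is a locally
Lipschitz Finsler metric, and in a chart $d_p(x,x+v)$ differs from $|v|$ by a
locally uniform quadratic error. The $d_p$-length of a path is therefore its
Finsler length, and $f$ is an isometry of the Finsler manifolds $U$ and $U'$. By
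the theorem of Matveev and Troyanov \cite{MT}, a distance preserving bijection
between Finsler manifolds with locally H\"older continuous metrics is a $C^1$
diffeomorphism whose differential preserves the norms.

\smallskip
For $p=1$, Step~\ref{Sa} says that $df$ is a diameter preserving linear
bijection between two spaces of functions $\mu\mapsto k_\mu(v)$. In the
language of \cite{GM}, the cone $N_\alpha(x)\cap(-N_\beta(x))$ consists of the
functions with extremal pair $(\alpha,\beta)$. The next step records how $df$
acts on such pairs, in a form that suits every finite $p$.

In Steps \ref{Sb}--\ref{Se} we assume that $p<\infty$. Define the analytic
fields of positive semidefinite quadratic forms
\[
Q_{\alpha\beta}=(k_\alpha-k_\beta)^2\quad\text{if }p=1,\qquad
Q_{\alpha\beta}=k_\alpha^2+k_\beta^2\quad\text{if }p>1.
\]
We consider the countably many relations
\begin{equation}\label{E:pair}
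Q_{\alpha\beta}=f^*Q_{\alpha'\beta'}\qquad
(\alpha\ne\beta\text{ in }\cC,\ \alpha'\ne\beta'\text{ in }\cC').
\end{equation}

\begin{step}\label{Sb}
Let $x\in X$. For every $\alpha\in\cC$ there are $\beta,\alpha',\beta'$ such
that \eqref{E:pair} holds at $x$. Moreover, there are finitely many relations
\eqref{E:pair} valid at $x$ whose left-hand sides have a positive definite sum
at $x$.
\end{step}

By (b), there is a dense open set of vectors $v\in T_x\T$ for which
\[
v\in\operatorname{int}N_\alpha,\quad -v\in\operatorname{int}N_\beta,\quad
df(v)\in\operatorname{int}N_{\alpha'},\quad
-df(v)\in\operatorname{int}N_{\beta'}
\]
with some curves $\alpha,\beta,\alpha',\beta'$. Every $\alpha$ occurs, because
$N_\alpha$ has interior points. Near such a $v$ the linear forms
\[
a=k_\alpha,\quad b=-k_\beta,\quad a'=k_{\alpha'}\circ df,\quad
b'=-k_{\beta'}\circ df
\]
are positive, so $\alpha\neq\beta$ and $\alpha'\ne\beta'$. By Step~\ref{Sa},
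\begin{equation}\label{E:power}
a^p+b^p=a'^p+b'^p
\end{equation}
near $v$. This gives \eqref{E:pair} if $p=1$ or $p=2$.

For the other values of $p$, compare the Hessians of the two sides of
\eqref{E:power}. As $a,b$ are independent, the forms $a',b'$ span the same
plane as $a,b$. Taking determinants in the coordinates $a,b$, we find that
$(ab)^{p-2}$ is a constant multiple of $(a'b')^{p-2}$. So the polynomials $ab$
and $a'b'$ are proportional, and $a',b'$ are positive multiples of $a,b$ in some
order. By \eqref{E:power} both factors are $1$, and \eqref{E:pair} follows.

Suppose that a vector $v_0\ne0$ lies in the kernel of every form
$Q_{\alpha\beta}$ obtained in this way. Let $v\to v_0$ within the dense set
above. The forms belonging to these vectors are uniformly bounded, so
$Q_{\alpha\beta}(v)=Q_{\alpha\beta}(v-v_0)\to0$. But
$Q_{\alpha\beta}(v)\ge\|v\|^2\to\|v_0\|^2>0$. Thus the kernels have trivial
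intersection, and so do finitely many of them.

\begin{step}\label{Sc}
The map $f$ is analytic on a dense open subset of $U$. If $f$ is analytic on a
nonempty connected open set $O$, then for every $\alpha\in\cC$ there are
$\beta,\alpha',\beta'$ such that \eqref{E:pair} holds throughout $O$.
\end{step}

Each relation \eqref{E:pair} holds on a closed subset of $U$, since $f$ is
$C^1$. There are only countably many finite lists of relations. By
Step~\ref{Sb} and Baire's theorem, every nonempty open subset of $U$ contains
another one on which all the relations of one list hold and have a positive
definite sum. There $f$ is a $C^1$ isometry between two analytic Riemannian
metrics. It intertwines their exponential maps, so it is analytic.

In the same way, for a given $\alpha$, one of the relations with first index
$\alpha$ holds on a nonempty open subset of $O$. By analyticity it holds on
$O$.

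\begin{step}\label{Sd}
Let $O$ be a small coordinate ball on which $f$ is analytic. For all $\alpha$
in a subset of $\cC$ which is dense in $\PML$, the function $\ell_\alpha$ is a
constant multiple of $\ell_{\gamma'}\circ f$ on $O$ for some $\gamma'\in\cC'$.
\end{step}

The holonomies of $x$ and $f(x)$ can be represented by matrices in
$\mathrm{SL}_2(\R)$ depending analytically on $x\in O$. Take the matrices of
finite generating sets of $\pi_1(S)$ and $\pi_1(S')$. Their entries and the
first partial derivatives of these entries generate a field over $\R$. Let
$E_0$ be its algebraic closure inside the field $\F$ of the Lemma. Then $E_0$
has finite transcendence degree.

Let $\Lambda$ consist of the functions $\ell_\gamma$ and
$\ell_{\gamma'}\circ f$ on $O$, where $\gamma\in\cC$ and $\gamma'\in\cC'$. For
$\ell\in\Lambda$, the function $2\cosh(\ell/2)$ is a trace up to sign. It
follows that $e^{\ell/2}$ and the first partial derivatives of $\ell$ belong to
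$E_0$. We may therefore apply the Lemma to the $\Q$-span $W$ of
$\R\cup\Lambda$. Put $E=E_0(Y)$, and let $(t_j)$ be a basis of a complement of
$Y$ in $W$. Then $E[t_j]$ is a polynomial ring, and each $\ell\in\Lambda$ has
the form
\begin{equation}\label{E:linear}
\ell=y+\sum_jq_jt_j\qquad(y\in Y,\ q_j\in\Q).
\end{equation}

Suppose that $\ell_\alpha\notin Y$. Then $\ell_\alpha$ has degree one, so it is
a prime element of $E[t_j]$. Take the relation \eqref{E:pair} supplied by
Step~\ref{Sc}, and evaluate it on a coordinate vector field $\partial$ with
$\partial\ell_\alpha\not\equiv0$. The result is an identity in $E(t_j)$ built
from four fractions $\partial\ell/\ell$ whose numerators lie in $E$. If
$\ell_\alpha$ divided none of $\ell_\beta$, $\ell_{\alpha'}\circ f$,
$\ell_{\beta'}\circ f$, the left-hand side would have a double pole at the
prime $\ell_\alpha$ and the right-hand side would have none. Hence one of these
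three functions equals $e\ell_\alpha$ with $e\in E$. Comparing coefficients in
\eqref{E:linear}, we get $e\in\Q$. This function is not $\ell_\beta$, since
$k_\alpha\neq k_\beta$. So $\alpha$ has the required property.

It remains to show that the curves with $\ell_\alpha\notin Y$ are dense. Fix
$\gamma\in\cC$ and a curve $\beta$ crossing it, and let $\beta_j$ be the image
of $\beta$ under $j$ Dehn twists about $\gamma$. Then $\beta_j\to\gamma$ in
$\PML$. On a suitably parametrized twist line of $\gamma$ we have
$\ell_{\beta_j}(t)=h(t+j)$, where $h$ is convex, has bounded derivative and
tends to infinity at both ends \cite{Ke1}. Thus $h''$ is a nonzero integrable
function. Its translates are linearly independent over $\R$, as the Fourier
transform shows. So the functions $\ell_{\beta_j}$ are linearly independent on
$\T$ and, by analyticity, on $O$. The real span of $Y$ has finite dimension and
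contains only finitely many of them. Hence $\gamma$ is a limit of curves with
$\ell_\alpha\notin Y$, and the density follows from (a).

\begin{step}\label{Se}
With $O$ as in Step~\ref{Sd}, the map $f|_O$ extends to a spectral map.
\end{step}

The set of those $\mu\in\ML$ for which
\begin{equation}\label{E:match}
\ell_\mu=\ell_{\mu'}\circ f\quad\text{on }O
\end{equation}
with some $\mu'\in\ML'$ is closed. Indeed, if $\mu_j\to\mu$, the corresponding
$\mu_j'$ have bounded length at a point of $f(O)$, so a subsequence converges.
By Step~\ref{Sd}, every $\mu$ occurs in \eqref{E:match}. The same reasoning for
$f^{-1}$ shows that every $\mu'$ occurs.

By (a), we can now choose finitely many pairs $(\mu_i,\mu_i')$ satisfying
\eqref{E:match} so that both $I=(\ell_{\mu_i})_i$ and $I'=(\ell_{\mu_i'})_i$
are proper analytic embeddings. Their images $\Sigma,\Sigma'$ are closed
connected analytic submanifolds of the same Euclidean space, and $I(O)$ is open
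in both. The interior of $\Sigma\cap\Sigma'$ in $\Sigma$ is also closed in
$\Sigma$: a limit point lies in $\Sigma'$, and the local analytic equations of
$\Sigma'$ at that point vanish on $\Sigma$ by the identity theorem. Thus
$\Sigma\subset\Sigma'$, and by symmetry $\Sigma=\Sigma'$.

The analytic diffeomorphism $\Phi=I'^{-1}\circ I$ extends $f|_O$. The
identities \eqref{E:match} continue analytically to $\T$, so $\Phi$ is
spectral.

\begin{step}\label{Sf}
Every spectral map is induced by a homeomorphism $S\to S'$.
\end{step}

As in \cite{Iv} and \cite{Wa1}, we reduce this to the complex of curves. Let
$\Phi$ be spectral. If $\ell_\mu=\ell_{\mu'}\circ\Phi$, then $d\Phi$ maps
$N_\mu$ onto $N_{\mu'}$. By (b), there are therefore a bijection
$\alpha\mapsto\alpha'$ from $\cC$ to $\cC'$ and numbers $q_\alpha>0$ with
$\ell_{\alpha'}\circ\Phi=q_\alpha\ell_\alpha$. Formula \eqref{E:collar} gives
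$i(\alpha',\beta')=q_\beta\, i(\alpha,\beta)$. By symmetry, $q_\alpha=q_\beta$
whenever $\alpha$ and $\beta$ cross. Any two curves are crossed by a third, so
$q_\alpha$ is a constant $q$, and
\begin{equation}\label{E:int}
i(\alpha',\beta')=q\,i(\alpha,\beta).
\end{equation}

If $\dim\T=2$, both surfaces are $S_{1,1}$ and $q=1$. Our bijection is then an
automorphism of the Farey graph, so it is induced by a homeomorphism.

Otherwise it is an isomorphism of the complexes of curves, and we use the
theorems of Ivanov, Korkmaz and Luo \cite{Iv,Ko,Lu}. The only distinct surfaces
with isomorphic complexes of positive dimension are the pairs
$\{S_{1,2},S_{0,5}\}$ and $\{S_{2,0},S_{0,6}\}$. Every automorphism of such a
complex is induced by a homeomorphism, provided that in the case of $S_{1,2}$
it preserves the set of separating curves.

Let $m(\alpha)$ be the least positive value of $i(\alpha,\cdot)$ on $\cC$. It
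is $2$ if $\alpha$ separates and $1$ otherwise, and \eqref{E:int} gives
$m(\alpha')=q\,m(\alpha)$. The function $m$ is constant on a punctured sphere,
but not on $S_{1,2}$ or $S_{2,0}$. This excludes the two exceptional pairs.
Hence $S$ and $S'$ are homeomorphic, $q=1$, and separating curves are
preserved. So the bijection is again induced by a homeomorphism.

After composing $\Phi$ with the inverse of the induced map, we have
$\ell_\alpha\circ\Phi=\ell_\alpha$ for all $\alpha$. By (a), $\Phi$ is then the
identity.

\begin{step}\label{Sg}
The theorem holds for $p<\infty$.
\end{step}

Let $\Gamma$ be the set of maps $\T\to\T'$ induced by homeomorphisms. For
$\Phi\in\Gamma$ put
\[
U_\Phi=\{x\in U: f(x)=\Phi(x),\ d_xf=d_x\Phi\}.
\]
These sets are closed in $U$. They form a locally finite family, because the
extended mapping class group acts properly discontinuously. Their union is
dense by Steps \ref{Sc}, \ref{Se} and \ref{Sf}, so it equals $U$. They are
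pairwise disjoint, since the members of $\Gamma$ are isometries of the
Weil--Petersson metric and are thus determined by their value and differential
at one point. As $U$ is connected, $U=U_\Phi$ for a single $\Phi$.

\smallskip
From now on $p=\infty$, $U=\T$ and $U'=\T'$.

\begin{step}\label{Sh}
For every $\alpha\in\cC$ and every relatively compact set $C\subset\T$ there is
a nonempty open set $V\subset\T$ such that
\[
d_\infty(x,z)=u_\alpha(z)-u_\alpha(x)\qquad(x\in V,\ z\in C).
\]
\end{step}

Use Fenchel--Nielsen coordinates for a pants decomposition containing $\alpha$,
with twists measured as angles. Let $V$ be the set where
$\ell_\alpha<\varepsilon\le 1$, while the twists and the logarithms of the
other lengths lie in $(-1,1)$. For $x\in V$ and $z\in C$ let $w_x,w_z$ be the
half-widths of the collars of $\alpha$.

The complements of these collars and of the standard cusp neighbourhoods stay
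in a compact family of surfaces with boundary, even as $\ell_\alpha(x)\to0$.
Since the twists are bounded, there is a homeomorphism $H:x\to z$ compatible
with the markings which is $B$-bi-Lipschitz off the collars and is given on the
collars by
\[
H(r,\theta)=(rw_z/w_x,\theta).
\]
Here $B$ is independent of $x$, $z$ and $\varepsilon$.

Put $K=\ell_\alpha(z)/\ell_\alpha(x)$. For small $\varepsilon$ we have
$w_z\le w_x$ and $K\ge\max\{B,1\}$, so the formula for the collar metric shows
that $H$ is $K$-Lipschitz. As $\ell_\alpha(x)\cosh w_x$ is bounded, the
Lipschitz constant of $H^{-1}$ is $O(w_x)=O(\log K)$. This is also at most $K$
when $\varepsilon$ is small. Hence $d_\infty(x,z)\le\log K$, and the curve
$\alpha$ gives equality.

\begin{step}\label{Si}
For every $\alpha\in\cC$ the function $A=u_\alpha\circ f^{-1}$ has the form
$su_{\mu'}+c$ on $\T'$, where $s=\pm1$, $0\ne\mu'\in\ML'$ and $c\in\R$.
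\end{step}

Call the functions of this form \emph{elementary}. They are analytic. Let $C$
be nonempty, open and relatively compact, and take $V$ from Step~\ref{Sh}. Then
\[
d_\infty(y,w)=A(w)-A(y)\qquad(y\in f(V),\ w\in f(C)).
\]
Fix $y\in f(V)$. For $w\in f(C)$, the compactness of $\PML'$ provides $s$ and
$\mu'$ with $d_\infty(y,w)=s(u_{\mu'}(w)-u_{\mu'}(y))$. The $C^1$ function
\[
y_1\mapsto A(w)-A(y_1)-s\bigl(u_{\mu'}(w)-u_{\mu'}(y_1)\bigr)
\]
is nonnegative on $f(V)$ and vanishes at $y$. Hence $sk_{\mu'}(y)=d_yA$. By
(b), for each sign $s$ this equation has at most one solution in $\PML'$, and
it does not involve $w$. So $y$ determines at most two elementary functions,
each equal to $A$ at $y$, such that at every point of $f(C)$ the function $A$
agrees with one of them. In particular, $A$ is locally elementary on a dense
open subset of $f(C)$.

Let $\varphi$ be an elementary function which equals $A$ on a nonempty open
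subset of $f(C)$. By analyticity, for every $y\in f(V)$ it is one of the
functions determined by $y$. Thus $\varphi=A$ on $f(V)$, and this determines
$\varphi$ uniquely. Consequently $A=\varphi$ on a dense subset of $f(C)$, and
so on all of $f(C)$. Letting $C$ increase to $\T$ proves the assertion.

\smallskip
We can now finish the proof. By Step~\ref{Si} and the compactness argument of
Step~\ref{Se}, every $0\ne\mu\in\ML$ satisfies
\[
\ell_\mu=(\ell_{\mu'}\circ f)^s
\]
for some $0\ne\mu'\in\ML'$ and $s=\pm1$, and each sign occurs on a closed subset
of $\PML$. Any two length functions on $\T'$ can be made to tend to infinity
simultaneously, by pinching a curve which crosses both laminations. So their
product is not constant, and no $\mu$ admits both signs. Since $\PML$ is
connected, the sign is the same for all $\mu$.

If it were $-1$, the same observation would allow the lengths of two crossing
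curves on $S$ to tend to zero simultaneously, contrary to (c). Thus $s=1$. The
same holds for $f^{-1}$, so $f$ is spectral, and Step~\ref{Sf} applies.
\end{proof}

\begin{remark}
Two questions are left open. The first is whether the local statement also
holds for $d_\infty$. Step~\ref{Sb} breaks down there, because the maximum of
$\|v\|$ and $\|{-v}\|$ records only one member of an extremal pair. The second
is the linear problem closest to \cite{GM}: if there is a single diameter
preserving linear bijection $T_x\T(S)\to T_y\T(S)$, must the hyperbolic
surfaces $x$ and $y$ be isometric? For Thurston's asymmetric norm this is the
infinitesimal rigidity proved in \cite{DLRT,Pa,HOP}.
\end{remark}

\end{document}
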